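\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\zz}{\mathsf z}
\newcommand{\nn}{\mathsf n}
\newcommand{\fk}{\mathfrak}
\newcommand{\cl}{\mathcal}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title[Stationary measures on arbitrary homogeneous spaces]{Stationary measures for semisimple group actions on arbitrary homogeneous spaces}
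\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a linear Lie group, $R<G$ any closed subgroup, and $\mu$ a probability measure with finite first moment, Zariski-dense in a semisimple subgroup $H$ without compact factors. We classify the $\mu$-stationary probability measures on $G/R$. Each ergodic one is obtained by twisting a measure that is invariant, up to finite index, for the action given by a second morphism $H\to G$. No expansion along fibres is assumed. This covers all the homogeneous bundles over flag varieties studied by Gorodnik, Li and Sert for $H=\SL_2(\R)$, including the case left open there. For diagonal fibre actions we need no moment assumption.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a real Lie group and $X=G/R$ its quotient by a closed subgroup. A probability measure $\mu$ on $G$ defines a random walk on $X$, whose long-term statistics are described by the stationary probability measures, those $\nu$ with $\mu*\nu=\nu$. Suppose that the support of $\mu$ generates a group whose Zariski closure is semisimple without compact factors. The stationary measures are then understood for two opposite kinds of subgroup $R$.

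When $R$ is discrete, the ergodic stationary measures are invariant and homogeneous. This is due to Benoist--Quint \cite{BQ1,BQ2} for lattices and compactly supported $\mu$, and to Eskin--Lindenstrauss \cite{EL} for all discrete subgroups under a first moment condition. When $R$ is parabolic, the ergodic stationary measures live on compact orbits of the Zariski closure and are usually not invariant; see Furstenberg \cite{Fu}, Guivarc'h--Raugi \cite{GR} and Benoist--Quint \cite{BQ3}.

Sargent--Shapira \cite{SS} began the study of spaces combining the two behaviours, with the space of $2$-lattices in $\R^3$. Gorodnik--Li--Sert \cite{GLS} considered bundles over flag varieties with fibre $S/\Lambda$, where $S$ is semisimple and $\Lambda$ is discrete, and Zariski closure $\SL_2(\R)$ or $\PGL_2(\R)$. There the answer depends on how a Borel subgroup acts on a fibre. If it acts through a diagonal group (their Case 2.2), stationary measures are products of the Furstenberg measure with a diagonal-invariant measure \cite[Theorem 1.1]{GLS}. If it acts with finite kernel (Case 2.3), they reduce the problem to discrete quotients under an irreducibility assumption, and leave the rest open. For other spaces with non-discrete stabilizers, see \cite{BB,AS}.

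This article gives one description valid for every closed subgroup $R$ and every semisimple group without compact factors.

\begin{center}$*\quad *\quad *$\end{center}

We fix the following notation. The group $G$ is a closed subgroup of a real general linear group, $R<G$ is closed, and $X=G/R$. For a subalgebra $\fk r$ of $\Lie G$, let $X_{\fk r}$ be the set of points whose stabilizer has Lie algebra $\fk r$. If non-empty, it is an orbit of the normalizer $N_G(\fk r)$, and is the quotient of a Lie group by a discrete subgroup. In the setting of \cite{GLS} these sets are the fibres over the flag variety. A probability measure is \emph{homogeneous} if it is carried by one orbit of its stabilizer.

Let $H$ be the group of real points of a simply connected semisimple algebraic group, without compact factors. It acts on $X$ through a morphism $H\to G$, which we omit from the notation. Let $H=KAN$ be an Iwasawa decomposition and $P=MAN$ the associated minimal parabolic subgroup. The probability measure $\mu$ on $H$ is Zariski-dense, and $\Gamma$ is the closed subgroup generated by its support. It has finite first moment if $\int\log\|\Ad g\|\,d\mu(g)<\infty$. Replacing $\mu$ by $(\mu+\delta_e)/2$ does not change the stationary measures, so we always assume $\mu(\{e\})\geq 1/2$.

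Let $(B,\beta)$ be the space of sequences $b=(b_1,b_2,\ldots)$ of independent letters with law $\mu$. Furstenberg's boundary map $B\to H/P$ lifts to an equivariant map $\xi_\mu:B\to H/P_\mu$, where $P_\mu$ is a finite-index subgroup of $P$, minimal for this property (see \cite{GR} and \S\ref{s.base}). We denote the law of $\xi_\mu$ by $\nu_\mu$.

\begin{definition}
A \textbf{twisting pair} $(\psi,m)$ consists of a morphism $\psi:H\to G$ and a probability measure $m$ on $X$ such that the orbit $F=\psi(\Gamma)m$ is finite and $\psi(p)^{-1}p$ preserves $m$ for every $p\in AN$.
\end{definition}

By Zariski density, $\psi(H)$ normalizes the identity component of the stabilizer of $m$. It follows that for $m'\in F$ the measure $\Theta(h,m')=h\psi(h)^{-1}m'$ depends only on $hAN$ and $m'$. Clearly $\Theta(gh,\psi(g)m')=g\Theta(h,m')$ for $g\in\Gamma$. So each stationary probability measure $\lambda$ on the compact space $H/AN\times F$ gives a stationary measure
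\begin{equation}\label{e.model}
\nu=\int h\psi(h)^{-1}m'\,d\lambda(hAN,m')
\end{equation}
on $X$. Our main result is that there are no others.

\begin{theorem}[Measure classification]\label{t.main}
Suppose that $\mu$ has finite first moment. Every ergodic $\mu$-stationary probability measure $\nu$ on $X=G/R$ is of the form \eqref{e.model}. One can arrange that $m$ is carried by a set $X_{\fk r}$ with $\fk r$ normalized by $\psi(H)$, and that $\lambda$ is right $M^\circ$-invariant and projects to the right $(M\cap P_\mu)$-invariant lift of $\nu_\mu$.
\end{theorem}

\begin{remark}
1. If $\psi$ is the given morphism, $\nu$ is invariant. If $\psi$ is trivial, $m$ is $AN$-invariant, as in Case 2.2 of \cite{GLS}. Their decomposable case, which includes the invariant section found in \cite{SS}, corresponds to a morphism $\psi$ extending the action of $AN$ on a fibre. In general $\psi$ extends this action only modulo symmetries of $m$.

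2. Groups such as $\PGL_2(\R)$ are covered by passing to the first return of the walk to the identity component and lifting it to $H$. This keeps the first moment finite, and stationary measures remain stationary \cite[Chapter 5]{BQbook}.
\end{remark}

For smooth step distributions, Furstenberg \cite{Fu} related stationary measures to $P$-invariant ones. We obtain such a correspondence for singular, for instance finitely supported, measures $\mu$.

\begin{corollary}[Parabolic invariance]\label{c.par}
Suppose that $\mu$ has finite first moment, and that either $\Gamma=H$ or no simple factor of $\Lie H$ embeds in $\Lie N_G(R^\circ)/\Lie R$. Then
\begin{equation}\label{e.corr}
m\longmapsto\int hm\,d\nu_\mu(hP_\mu)
\end{equation}
is a bijection from the $P_\mu$-invariant probability measures on $X$ onto the $\mu$-stationary ones.
\end{corollary}

In the situation of \cite[Theorem 1.1]{GLS} we can remove the moment assumption, and allow any $H$ and any fibre.

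\begin{theorem}[Diagonal fibre action, no moment assumption]\label{t.diag}
Let $Y$ be a locally compact second countable $P$-space on which $N$ acts trivially. For any Zariski-dense $\mu$, formula \eqref{e.corr} is a bijection from the $P_\mu$-invariant probability measures on $Y$ onto the $\mu$-stationary probability measures on $H\times_PY$.
\end{theorem}

Theorem \ref{t.main} follows from a stronger statement, in the spirit of Ratner's theorem, in which only $N$ acts on the fibre. A \emph{family} is a measurable map $\Phi$ from $\{(b,h)\in B\times H:hP_\mu=\xi_\mu(b)\}$ to $\Prob(X)$ such that, almost everywhere,
\begin{equation}\label{e.family}
\Phi(gb,gh)=\Phi(b,h)\quad(\mu\text{-a.e. }g),\qquad \Phi(b,hn)=n^{-1}\Phi(b,h)\quad(n\in N).
\end{equation}
Here $gb$ is concatenation, and $h$ is distributed according to Haar measure on its coset. Extreme points of the convex set of families are called \emph{ergodic}. The limit measures $\nu_b=\lim b_1\cdots b_r\nu$ of a stationary measure give the family $h^{-1}\nu_b$.

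\begin{theorem}[Homogeneous components]\label{t.fam}
Suppose that $\mu$ has finite first moment and let $\Phi$ be an ergodic family. There are a subalgebra $\fk r$, a morphism $\psi:H\to N_G(\fk r)$ and a finite $\psi(\Gamma)$-orbit $F\subset\Prob(X_{\fk r})$ such that $\psi(h)\Phi(b,h)$ belongs to $F$ and depends only on $(b,hP^\circ)$. Each element of $F$ is a finite convex combination of homogeneous measures.
\end{theorem}

Thus the limit measures of any stationary measure are averages of homogeneous measures, taken over an $A$-invariant measure on the space of ergodic families. This should be compared with \cite[Conjecture 1.8]{GLS}, which asks for a single homogeneous measure in Case 2.3. We do not claim that form: by Theorem \ref{t.diag}, an average is needed whenever a factor of the fibre carries only a chaotic diagonal action.

We do not determine the optimal moment condition in Theorem \ref{t.main}, and we do not treat equidistribution. Semisimplicity, on the other hand, cannot be weakened to reductivity.

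\begin{example}
For $\nu$ as in \eqref{e.model}, the orbit $\Gamma\nu$ is tight. Now let $G=\SL_2(\R)\times\operatorname{Aff}^+(\R)$, and let $\gamma_0,\gamma_1$ freely generate a discrete subgroup of $\SL_2(\R)$. Put $\phi_i(x)=(x+2i)/3$, and let $R$ be generated by the $(\gamma_i,\phi_i)$. The elements $g_i=(\gamma_i,\phi_0)$ generate a group with reductive Zariski closure. The orbit of the base point under the translations is a closed line in $G/R$, on which $g_i$ acts as $\phi_i$ in a suitable coordinate. The Cantor measure $\nu$ on this line is stationary for $(\delta_{g_0}+\delta_{g_1})/2$, and $g_0^{-n}\nu$ escapes to infinity.
\end{example}

\subsection{Ideas of proofs}\hfill

\textbullet\ \textbf{Drift.} We take two points whose pasts agree up to depth $r$ and insert the same random word at that depth. If their displacement stays bounded, its limit preserves the family. This combines the shearing arguments of Ratner \cite{Ra} and Margulis--Tomanov \cite{MT} with the tail $\sigma$-algebra of \cite{BQ1}. Comparing different pasts comes from \cite{EM,EL}, and the limit displacement contains the cross-ratio used in \cite{GLS}.

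\textbullet\ \textbf{An information inequality.} The difficulty is to find such pairs when the fibre is not expanded. We observe the point, with noise, at each depth. If the family has no unipotent symmetry, the drift shows that each new observation carries almost no information. The observations then say almost nothing about the deeper past. So two points with the same observations can have nearly independent pasts and bounded displacement. This step is related to Ledrappier's invariance principle \cite{Le}, and the bookkeeping is the conservation law for directed information \cite{MM}.

\textbullet\ \textbf{Extension and induction.} A single such pair forces the action of $N$ to extend to $\Lie H$. If there is a unipotent symmetry instead, Ratner's theorem lowers the dimension, as in \cite{BQ2}. The classification on discrete quotients is used at the end as a black box.

\medskip
Section \ref{s.prelim} sets up families and proves Theorem \ref{t.diag}. Section \ref{s.drift} contains the drift argument, and Section \ref{s.class} proves the remaining results.

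\section{Preliminaries: cocycles, families and stationary measures}\label{s.prelim}

\subsection{The open cell and the limit set}
Gothic letters denote Lie algebras and bold letters complex algebraic groups. Put $Z=MA$. Let $\bar N$ be opposite to $N$, and set $\bar P=\bar NZ$ and $\cl F=\bar P\backslash H$. For $g$ in the open cell $\bar NZN$, write $\zz(g)$ and $\nn(g)$ for its components in $Z$ and $N$. The regular function on $H$ given by $\delta(\bar nzn)=\det(\Ad z|_{\fk n})^2$ vanishes exactly off the open cell. We call $\bar Pg$ and $hP$ \emph{transversal} if $\delta(gh)\ne0$. We call $g\in H$ \emph{generic} if $gPg^{-1}$ is opposite to $P$. The generic elements form one dense open orbit of $N\times P$ acting on the two sides. We write $\|g\|$ for the norm of $\Ad g$ with respect to the usual $K$-invariant scalar product.

Let $\Gamma^+$ be the semigroup generated by the support of $\mu$. Let $T$ be the shift on $B$, and put $w_r=b_1\cdots b_r$. We use the following classical facts \cite{GM}, \cite[Chapters 6 and 10]{BQbook}.
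\begin{itemize}
\item There are unique stationary measures $\nu_F$ on $H/P$ and $\nu^-$ on $\cl F$. They give no mass to proper subvarieties, and $\nu_F$ is the law of an equivariant map $\xi:B\to H/P$.
\item The semigroup $\Gamma^+$ contains a loxodromic element.
\item Write $w_r\in\bar Nak$ with $a\in A$, $k\in K$. If $\mu$ has finite first moment, then almost surely $\alpha(\log a)\to\infty$ for every positive root $\alpha$.
\end{itemize}
By uniqueness, the support $\cl L$ of $\nu^-$ is $\Gamma^+$-minimal. Since $\mu(\{e\})>0$, every limit of the laws of $\bar Pw_r$ is stationary, so these laws converge to $\nu^-$.

Approximation by functions of finitely many letters gives one more fact.
\begin{itemize}
\item[$(*)$] Let $f$ be a measurable map from $B$ to a separable metric space. If $b,b'$ both have law $\beta$ and share their first $r$ letters, then $d(f(b),f(b'))\to0$ in probability as $r\to\infty$, uniformly in the coupling.
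\end{itemize}

The next lemma is a variant of a known property of limit sets, cf.\ \cite{Wi}.

\begin{lemma}\label{l.an}
Let $O\subset\cl F$ be a connected open set meeting $\cl L$, and let $f$ be an analytic map from $O$ to a Lie group. If $f(O\cap\cl L)$ lies in a closed subgroup, then so does $f(O)$, with the same subgroup.
\end{lemma}

\begin{proof}
Using local coordinates on the coset space, it suffices to show that a real analytic function $f$ on such a set $O$, vanishing on $O\cap\cl L$, is zero. Let $g\in\Gamma^+$ be loxodromic. Its attracting point lies in $\cl L$, and by minimality we may assume that it lies in $O$. After conjugation, $g=ma\in MA$ and this point is the origin of the chart $\fk n$, on which $g$ acts by $\Ad g^{-1}$.

If $f\neq0$, expand it in eigenfunctions of $\Ad a^{-1}$. Let $f_0$ be the non-zero polynomial with the largest eigenvalue $c$ in this expansion. For $E\in\cl L\cap\fk n$ and $n$ large,
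\[0=c^{-n}f(\Ad g^{-n}E)=f_0(\Ad m^{-n}E)+o(1).\]
Letting $m^n\to e$ gives $f_0(E)=0$. So $\nu^-$ is carried by a proper subvariety, a contradiction.
\end{proof}

\begin{lemma}\label{l.gen}
Let $\bar v\in\bar N$ be generic. A Lie subgroup of $Z$ containing $\zz(x\bar v)$ for all $x\in N$ near $e$ contains $Z^\circ$.
\end{lemma}

\begin{proof}
Let $\fk z_1$ be its Lie algebra. The right logarithmic derivative of the rational map $x\mapsto\zz(xg)$ takes values in $\fk z_1$ when $g=\bar v$. Since $\zz(xngp)=\zz(xng)\zz(p)$, the same holds for all generic $g$, and by continuity for all $g\in\bar N$. At $x=e$ this says that $\pi_0(\Ad g^{-1}\fk n)\subset\fk z_1$, where $\pi_0$ is the projection to $\fk z$ along $\bar{\fk n}+\fk n$. Hence $\pi_0[\bar{\fk n},\fk n]\subset\fk z_1$. Now $\bar{\fk n}+\pi_0[\bar{\fk n},\fk n]+\fk n$ is an ideal, and it is all of $\fk h$ because $H$ has no compact factors.
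\end{proof}

\subsection{The extension of the shift by $Z$}\label{s.base}
Write $\xi(b)=\bar n_bP$ with $\bar n_b\in\bar N$. The pairs $(b,hN)$ with $hP=\xi(b)$ are parametrized by $B\times Z$ through $h=\bar n_bz$. In these coordinates, $g\cdot(b,hN)=(gb,ghN)$ reads
\[g\cdot(b,z)=(gb,\zz(g\bar n_b)z).\]
The measure $\hat\beta=\beta\otimes dz$ is stationary. A function $f$ is \emph{invariant} if $f(g\cdot q)=f(q)$ for $\mu$-a.e.\ $g$ and a.e.\ $q$. The following result is close to the non-arithmeticity theorems of \cite{Be,GR}. It needs no moment assumption.

\begin{proposition}\label{p.base}
Every invariant function on $B\times Z$ is right $Z^\circ$-invariant.
\end{proposition}

\begin{proof}
We may assume that $f$ is bounded and, after a right convolution, that $f_b=f(b,\cdot)$ is continuous. Take independent words $w=w_r$ and $u$, with $u$ of length $n$, and an independent sequence $b$. Write $w\in\bar NAk$, and let $g_1\in k^{-1}\bar N$ satisfy $g_1P=\xi(b)$. Invariance gives $f_{wub}(\sigma z)=f_{wb}(z)$ for all $z$, where
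\[\sigma=\zz(wu\bar n_b)\zz(w\bar n_b)^{-1}=\zz(kug_1).\]
By $(*)$, as $r\to\infty$ both $f_{wb}$ and $f_{wub}$ are close in probability to a function independent of $(u,b)$. Passing to a limit in law, we get a pair $(f_\infty,k)$, independent of $(u,b)$, with the following properties. The function $f_\infty$ has the law of $f_b$, the point $\bar Pk$ has law $\nu^-$, and almost surely $\zz(kug_1)$ lies in the stabilizer $Z_1$ of $f_\infty$ for left translations.

Fix a typical $(f_\infty,k)$ and two typical sequences $b,b'$, giving $g_1,g_2$. Then $\bar v=g_1^{-1}g_2\in\bar N$ is generic. If $\bar Pku=\bar Pxg_1^{-1}$ with $x\in N$, then
\[\zz(x\bar v)=\zz(kug_1)^{-1}\zz(kug_2).\]
As $n$ and $u$ vary, the points $\bar Pku$ are dense in $\cl L$. So $\zz(x\bar v)\in Z_1$ whenever $x$ is near $e$ and $\bar Pxg_1^{-1}\in\cl L$, which includes $x=e$. Lemmas \ref{l.an} and \ref{l.gen} give $Z_1\supset Z^\circ$. Since $Z^\circ$ is normal, $f_\infty$ is right $Z^\circ$-invariant.
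\end{proof}

As $Z/Z^\circ$ is finite and $T$ is ergodic, $B\times Z$ has finitely many ergodic components, and $Z$ permutes them transitively. Fix one, $\cl B$, and let $Z_\mu\supset Z^\circ$ be its stabilizer. Each fibre of $\cl B\to B$ is one coset of $Z_\mu$. This defines $P_\mu=Z_\mu N$ and $\xi_\mu$.

\begin{proof}[Proof of Theorem \ref{t.diag}]
The limit measure $\nu_b$ of a stationary measure is carried by the fibre over $\xi(b)$. So $h^{-1}\nu_b\in\Prob(Y)$ is an invariant function on $\cl B$, hence a constant $m$. It follows that $m$ is $P_\mu$-invariant, and $\nu=\int\nu_b\,d\beta$ is given by \eqref{e.corr}. Conversely, for $P_\mu$-invariant $m$, formula \eqref{e.corr} gives a stationary measure with limit measures $\xi_\mu(b)m$. These determine $m$.
\end{proof}

\subsection{Families and generic points}
Let $S$ be a Lie group acting continuously on a locally compact second countable space $Y$, and let $\rho:N\to S$ be a morphism. Families with values in $\Prob(Y)$ are defined by \eqref{e.family}, with $N$ acting through $\rho$. On $\Omega=B\times Z\times Y$ put
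\[g\cdot(b,z,y)=\big(gb,\ \zz(g\bar n_bz),\ \rho(\nn(g\bar n_bz))y\big),\]
and let $T$ also denote the map that undoes the first letter. A family $\Phi$ is the same thing as a stationary measure $\hat\Phi$ on $\Omega$ projecting to $\hat\beta|_{\cl B}$, its fibre measures being $\Phi(b,\bar n_bz)$. The family is ergodic exactly when invariant functions are $\hat\Phi$-a.e.\ constant.

Every family $\Psi$ has a unique decomposition $\Psi=\int\Phi\,d\kappa(\Phi)$ into ergodic families. To see this, fix a bounded function $f_0>0$ on $B\times Z$ with integral one over $\cl B$, and disintegrate $f_0\hat\Psi$ over the invariant $\sigma$-algebra. This $\sigma$-algebra is independent of the $\cl B$-coordinate, since $\cl B$ is ergodic. So each component, divided by $f_0$, is a stationary measure projecting to $\hat\beta|_{\cl B}$.

From now on $\Phi$ is ergodic. The group
\[\cl N=\{(z_0,s)\in Z\times S:\ s\rho(n)s^{-1}=\rho(z_0nz_0^{-1})\text{ for all }n\in N\}\]
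acts on $\Omega$ by $(z_0,s)(b,z,y)=(b,zz_0^{-1},sy)$, and commutes with the maps $q\mapsto g\cdot q$. Let $\cl G$ be the stabilizer of $\hat\Phi$ in $\cl N$. It is a closed subgroup, and $(z_0,s)\in\cl G$ means that $z_0\in Z_\mu$ and $\Phi(b,hz_0)=s^{-1}\Phi(b,h)$ almost everywhere.

\begin{lemma}\label{l.generic}
There is a $\hat\Phi$-conull set of points, called typical, such that if $q$ and $\gamma q$ are both typical and $\gamma\in\cl N$, then $\gamma\in\cl G$.
\end{lemma}

\begin{proof}
We first check that the tail $\sigma$-algebra of $T$ is trivial. Let $\iota_r$ insert the letter $e$ after position $r$. Then $(\iota_r)_*\hat\Phi\le2\hat\Phi$ and $\iota_rq\to q$. So $f\circ\iota_r\to f$ locally in measure for every bounded measurable $f$. If $f$ is tail-measurable, then $f\circ\iota_r=f\circ\iota_0$, because $T^{r+1}\iota_r=T^{r+1}\iota_0$. Hence $f=f\circ\iota_0$. Writing $f=f_1\circ T$, we get $f_1=f$. So $f$ is invariant, hence constant.

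Put $A_rf(q)=\int f(w\cdot T^rq)\,d\mu^{\otimes r}(w)$. The reverse martingale theorem for $f_0\hat\Phi$ gives $A_rf/A_rf_0\to\hat\Phi(f)$ almost everywhere. Call $q$ typical if this holds for all $f=1_{B'}(b)\phi(z,y)$, with $B'$ in a fixed countable generating algebra and $\phi$ continuous with compact support. This class of functions is preserved by $\cl N$, and $A_rf(\gamma q)=A_r(f\circ\gamma)(q)$. So if $q$ and $\gamma q$ are typical, $\gamma_*\hat\Phi$ is a multiple of $\hat\Phi$. Projecting to $B\times Z$ shows that they are equal.
\end{proof}

\subsection{Inserting a word}\label{s.insert}
In this subsection $\mu$ has finite first moment. We fix a probability measure $\PP\le C\hat\Phi$ on $\Omega$ as follows. The sequence $b$ has law $\beta$. The coordinate $z$ is the product of a finite-valued function of $b$, chosen so that $(b,z)\in\cl B$, and an independent element, uniform in a compact neighbourhood of $e$ in $Z^\circ$. Finally $y$ has law $\Phi(b,\bar n_bz)$.

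Let $q=(b,z,y)$ have law $\PP$. Put $h=\bar n_bz$ and $\xi_r=\xi(T^rb)$, and write $w_r\in\bar Nak$. Then
\begin{equation}\label{e.frame}
w_r^{-1}h=g_1a^{-1},\qquad\text{where } g_1\in k^{-1}\bar Nz\ \text{ and }\ g_1P=\xi_r.
\end{equation}
Let $u$ be an independent word of length $n$, and let $q^u=w_ru\cdot T^rq$ be the point obtained by inserting $u$ at depth $r$. By \eqref{e.frame}, its coordinates in $Z\times Y$ are
\begin{equation}\label{e.insert}
\big(\zz(kug_1),\ \rho(axa^{-1})y\big),\qquad x=\nn(kug_1).
\end{equation}
The variables $k$, $u$, $\xi_r$ are independent, and $\nu_F$ gives no mass to proper subvarieties. So $g_1$, $x$ and $\zz(kug_1)$ are tight as $r\to\infty$. The map $(q,u)\mapsto q^u$ sends $\hat\Phi\otimes\mu^{\otimes n}$ to $\hat\Phi$, so the law of $q^u$ is at most $C\hat\Phi$. Therefore \emph{the points $q^u$ are tight, and each of their limits in law is dominated by $C\hat\Phi$.}

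\begin{lemma}\label{l.proj}
Let $N$ act unipotently on a finite-dimensional space $V$. An ergodic family on the projective space of $V$ is the Dirac mass at a constant $N$-fixed point.
\end{lemma}

\begin{proof}
Write $y=[v]$. Let $p_r$ be the polynomial map $x\mapsto\rho(axa^{-1})v$ on $N$, scaled to have norm one. Pass to a limit in law of $(p_r,k,g_1)$, jointly with the points $q^u$ for all lengths $n$. We have $\rho(n_0)p_r(x)=p_r(a^{-1}n_0a\,x)$ and $a^{-1}n_0a\to e$. So the limit polynomial $p\neq0$ takes $N$-fixed values. By Zariski density, for some $n$ we have $p(\nn(kug_1))\ne0$ with positive probability. On this event the $Y$-coordinate of the limit of $q^u$ is $N$-fixed. So the set of fixed points has positive measure, and by ergodicity full measure. Then $y$ is an invariant function, hence constant.
\end{proof}

\subsection{Results on discrete quotients}
Let $\Lambda$ be a discrete subgroup of a Lie group $S$. We use two known theorems.

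\begin{theorem}[Ratner {\cite[Theorems 1 and 1.1]{Ra}}]\label{t.ratner}
Every ergodic probability measure on $S/\Lambda$ for an $\Ad$-unipotent one-parameter subgroup is the invariant measure on a closed orbit $gL\Lambda$. Here $L$ belongs to a countable collection of closed connected subgroups depending only on $S$ and $\Lambda$.
\end{theorem}

\begin{theorem}[Benoist--Quint, Eskin--Lindenstrauss; see {\cite[Theorem 1.1]{PSS}}]\label{t.el}
Let $H$ act on $S/\Lambda$ through a morphism $H\to S$, and let $\mu'$ be a Zariski-dense probability measure on $H$ with finite first moment. Every ergodic $\mu'$-stationary probability measure is homogeneous and invariant under the support of $\mu'$.
\end{theorem}

\section{Semisimple Zariski closure: the drift argument}\label{s.drift}

In this section $\mu$ has finite first moment, $S$ is connected, $Y=S/\Lambda$ with $\Lambda$ discrete, and $\rho(N)$ is $\Ad$-unipotent. We prove the following dichotomy.

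\begin{proposition}\label{p.dich}
For an ergodic family $\Phi$ on $Y$, one of the following holds.
\begin{enumerate}
\item[(a)] Almost every $\Phi(b,h)$ is invariant under a fixed non-trivial $\Ad$-unipotent one-parameter subgroup centralizing $\rho(N)$.
\item[(b)] The derivative of $\rho$ extends to a morphism $\psi:\fk h\to\fk s$ such that, for every $E\in\fk p$, we have $\Phi(b,h\exp E)=\exp(-\psi E)\Phi(b,h)$ almost everywhere.
\end{enumerate}
\end{proposition}

\emph{We assume throughout that} (a) \emph{fails}. We may take $S$ simply connected. By Hochschild's form of Ado's theorem \cite{Ho}, $\fk s$ has a faithful finite-dimensional representation $V_0$ in which all ad-nilpotent elements act nilpotently. Let $\tau$ be the representation of $S$ on $V=V_0\oplus\fk s$, the second summand being the adjoint one. It takes values in the algebra $\cl E=\End V_0\oplus\End\fk s$, and $\tau\rho$ is polynomial. We identify $\fk s$ with its image in $\cl E$. On $\GL(V)$ put $\ell(g)=\log\max(\|g\|,\|g^{-1}\|)$, for an operator norm. This function is symmetric and subadditive.

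\subsection{The displacement of a pair}
Fix $\eps\in(0,1/4)$ and a compact neighbourhood $\cl U$ of $e$ in $S$ on which $\ell\circ\tau\le\eps$. Choose a finite Borel partition of $\Omega$ into \emph{classes} $\Omega_0,\Omega_1,\ldots$, and Borel lifts $\dot y\in S$ of the $Y$-coordinate, with the following properties. First, $\PP(\Omega_0)\le\eps$. Second, $\bar n_b$ is bounded off $\Omega_0$. Third, $\dot y'\dot y^{-1}\in\cl U$ for any two points of the same class other than $\Omega_0$.

For $\zeta=\bar Pg$ transversal to $\xi_r$, define
\[y_r(q,\zeta)=\rho(\nn(gw_r^{-1}h))\,\dot y\quad(q\notin\Omega_0),\qquad y_r(q,\zeta)=e\quad(q\in\Omega_0).\]
Two points $q,q'$ form an \emph{$r$-pair} if they have the same class, the same $z$ and the same first $r$ letters. Primes refer to $q'$. Their displacement is
\[D_r(\zeta)=y_r(q',\zeta)\,y_r(q,\zeta)^{-1}\in S.\]
It satisfies $D_r(\zeta)=D_{r-1}(\zeta b_r^{-1})$.

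Choose $d$ so that $\delta^d\cdot(\tau\rho\circ\nn)^{\pm1}$ are regular on $H$. Let $k_r,k'_r\in K$ represent $\xi_r,\xi'_r$. The two functions
\[\Pi_r^{\pm}(g)=\delta(gk_r)^d\,\delta(gk'_r)^d\,\tau D_r(\bar Pg)^{\pm1}\]
lie in a fixed finite-dimensional space $\cl R$ of regular functions on $H$. We take $\cl R$ stable under right translations, with all its elements transforming on the left under $\bar P$ like $\delta^{2d}$. We norm it by the supremum over $K$, and put $\Delta_r=\|\Pi_r^+\|+\|\Pi_r^-\|$. Now $\Pi_r^\pm$ is the right translate of $\Pi^\pm_{r-1}$ by $b_r^{-1}$, multiplied by a scalar bounded by a power of $\|b_r\|$. So
\begin{equation}\label{e.growth}
\Delta_r\le\|b_r\|^C\Delta_{r-1}.
\end{equation}

The points of $\cl F$ transversal to a given flag form a dense open set, so finitely many of them determine the elements of $\cl R$. By compactness, there is a finite Borel partition of $H/P$ into \emph{cells} $c$, each with $n_0$ \emph{nodes} $\zeta_{c,i}\in\cl F$ that determine the elements of $\cl R$ and are transversal to every point of the closure of $c$. Consequently,
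\begin{equation}\label{e.nodes}
\Big|\log\Delta_r-\max_i\ell(\tau D_r(\zeta_{c,i}))\Big|\le C\qquad\text{if }\xi_r,\xi'_r\in c.
\end{equation}
The cells and nodes do not depend on $\eps$.

We also need a coordinate form. For an $r$-pair outside $\Omega_0$, let $g_1,g_2$ be given by \eqref{e.frame} for $q,q'$. Put $\bar v=g_1^{-1}g_2\in\bar N$ and $s=\dot y'\dot y^{-1}$. Then for $x\in N$,
\begin{equation}\label{e.D}
D_r(\bar Pxg_1^{-1})=\rho\big(a\,\nn(x\bar v)a^{-1}\big)\,s\,\rho(axa^{-1})^{-1}.
\end{equation}

\subsection{Limits of displacements}

\begin{proposition}\label{p.drift}
Let $r_j\to\infty$, and let $(q_j,q'_j)$ be random $r_j$-pairs with both marginals $\PP$ and with $\Delta_{r_j}$ tight. Write $D_j(x)$ for \eqref{e.D}, with data $a_j,\bar v_j,s_j$. Along a subsequence, the pairs can be realized on one probability space so that almost surely the class stabilizes, $\Pi^\pm_{r_j}$ converge, $(\xi_{r_j},\xi'_{r_j})\to(\xi_\infty,\xi'_\infty)$, and the following hold outside $\Omega_0$.
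\begin{enumerate}
\item We have $s_j\to s\in\cl U$, $\bar v_j\to\bar v$, and $\alpha(\log a_j)\to\infty$ for all positive roots $\alpha$. Moreover $\bar v=e$ if $\xi_\infty=\xi'_\infty$, and $\bar v$ is generic if these flags are opposite.
\item The maps $D_j$ converge uniformly near $e$ to a map $D$ with values in $S$. Each of $\tau D(x)^{\pm1}$ is a polynomial divided by $\delta(x\bar v)^d$.
\item For all $x$ near $e$, we have $\gamma(x):=(\zz(x\bar v)^{-1},D(x))\in\cl G$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take words $u_n$ of each length $n$, independent of the pairs. By \S\ref{s.insert}, the class and the variables $k$, $g_1$, $g_2$, $\Pi^\pm$, $s$, $u_n$, $q^{u_n}$, $(q')^{u_n}$ are jointly tight. The theorems of Prokhorov and Skorokhod let us assume that they all converge almost surely, and that $\alpha(\log a_j)\to\infty$. This gives (1).

\textbf{Convergence in $S$.} On the set $\{x:\delta(x\bar v)\ne0\}$, the maps $(\tau D_j)^{\pm1}$ converge locally uniformly, with their derivatives, to limits of the stated form. So the $\fk s$-valued logarithmic derivatives of the $D_j$ converge. Since $D_j(e)=s_j$ converges, $D_j$ converges locally uniformly on the connected component $O$ of $e$ in this set. The limit $D$ is analytic. This gives (2).

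\textbf{The limit lies in $\cl N$.} Let $x\in O$ and $n_1\in N$. Put $x_j=a_j^{-1}n_1a_j$, which tends to $e$, and write $x\bar v_j\in\bar n_jz_jN$. Formula \eqref{e.D} gives
\[D_j(x_jx)=\rho\big(z_j^{-1}\,\nn(n_1a_j\bar n_ja_j^{-1})\,z_j\big)\,D_j(x)\,\rho(n_1)^{-1}.\]
As $a_j\bar n_ja_j^{-1}\to e$, we get $D(x)\rho(n_1)D(x)^{-1}=\rho(\zz(x\bar v)^{-1}n_1\zz(x\bar v))$. That is, $\gamma(x)\in\cl N$.

\textbf{The limit lies in $\cl G$.} The limits of $q_j^{u_n}$ and $(q'_j)^{u_n}$ have laws dominated by $C\hat\Phi$, so they are almost surely typical. They have the same $B$-coordinate. Suppose that $x=\nn(ku_ng_1)$, formed with the limit variables, lies in $O$. Then \eqref{e.insert} shows that the second point is the image of the first under $\gamma(x)$. So $\gamma(x)\in\cl G$ by Lemma \ref{l.generic}.

Here $\bar Pxg_1^{-1}=\bar Pku_n$, and $u_n$ is independent of $(k,g_1,\bar v,D)$. Also $\bar Pg_1^{-1}=\bar Pk\in\cl L$, and its $\Gamma^+$-orbit is dense in $\cl L$. By Fubini's theorem and closedness of $\cl G$, we get $\gamma(x)\in\cl G$ for all $x\in O$ with $\bar Pxg_1^{-1}\in\cl L$. Lemma \ref{l.an} gives (3).
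\end{proof}

Consider an outcome outside $\Omega_0$. Taking $x=e$ shows that $(e,s)\in\cl G$. Put
\[\varphi(x)=\big(\zz(x\bar v)^{-1},\ \tau(D(x)s^{-1})\big).\]
This is a regular map, defined over $\R$, from the irreducible variety $\{x\in\mathbf N:\delta(x\bar v)\ne0\}$ to $\mathbf Z\times\cl E_{\mathbb C}^\times$, and $\varphi(e)=e$. Its image generates a connected algebraic group $\mathbf J$, and for some $n$ the product of $n$ copies of $\varphi^{\pm1}$ maps onto $\mathbf J$ \cite[Proposition 2.2]{Bo}. Let $J$ be the identity component of the group of real points.

\begin{lemma}\label{l.J}
We have $\fk j\subset\Lie\cl G$. The group $\mathbf J$ is reductive, and $J$ is the product of a compact group and a central $\R$-diagonalizable group. If $\xi_\infty=\xi'_\infty$, then $\tau D\equiv\tau(s)$.
\end{lemma}

\begin{proof}
The product map is a submersion on a dense Zariski-open set, hence at some real points arbitrarily close to $(e,\ldots,e)$. So the image of $\cl G^\circ$ contains an open subset of $J$, and $\fk j\subset\Lie\cl G$.

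A nilpotent element of $\fk j$ has zero component in $\fk z=\fk m\oplus\fk a$. So it is an ad-nilpotent element of $\fk s$ that centralizes $\rho(N)$ and preserves $\Phi$. Since (a) fails, it is zero. Thus $\mathbf J$ is reductive and its derived group is compact over $\R$, which gives the second assertion.

If $\xi_\infty=\xi'_\infty$, then $\bar v=e$ and $\varphi$ is polynomial. Its composition with any character of $\mathbf J$ has no complex zero, so is constant. Hence $\varphi$ takes values in the derived group. It is then bounded on $N$, so constant.
\end{proof}

\subsection{The information inequality}
We write $I(\cdot\,;\cdot\mid\cdot)$ for conditional mutual information. Fix $\theta$ so large that $(1+\ell)e^{-\theta\ell}$ is Haar-integrable on $\GL(V)$. Let $\eta_{r,i}$ be independent random matrices, independent of $q$, with density proportional to $e^{-\theta\ell}$. By subadditivity, the relative entropy between the laws of $\eta g$ and $\eta g'$ is at most $\theta\ell(g'g^{-1})$.

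Let $q$ have law $\PP$, and let $c_r$ be the cell of $\xi_r$. The \emph{observation at depth $r$} is
\[O_r=\Big(c_r,\ \big(\eta_{r,i}\,\tau y_r(q,\zeta_{c_r,i})\big)_{i\le n_0}\Big).\]
Let $\cl O_r$ consist of $z$, the class of $q$, and $O_0,\ldots,O_r$. A \emph{copy given} some data will mean a second sample of $q$ and of the noise, conditionally independent of the first and with the same conditional law. Its $q$-marginal is again $\PP$. If the data include $\cl O_r$ and $b_{\le r}$, then $(q,q')$ is an $r$-pair and $\tau D_r(\zeta_{c_r,i})=(\eta'_{r,i})^{-1}\eta_{r,i}$. So \eqref{e.nodes} gives
\begin{equation}\label{e.noise}
\log\Delta_r\le C+\sum_i\big(\ell(\eta_{r,i})+\ell(\eta'_{r,i})\big).
\end{equation}

For $t\ge1$ put $I_{r,t}=I(b;O_r\mid\cl O_{r-1},b_{\le r+t})$.

\begin{lemma}\label{l.info}
All $I_{r,t}$ are finite, $I(b;\cl O_0)$ is finite, and
\[\limsup_{t\to\infty}\ \limsup_{r\to\infty}I_{r,t}\le\theta n_0\eps.\]
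\end{lemma}

\begin{proof}
Let $q'$ be a copy given $(\cl O_{r-1},b_{\le r+t},c_r)$. The chain rule and convexity of relative entropy give
\begin{equation}\label{e.KL}
I_{r,t}\le\operatorname{Ent}(c_r\mid b_{r+1},\ldots,b_{r+t})+\theta\sum_i\mathbb E\,\ell\big(\tau D_r(\zeta_{c_r,i})\big).
\end{equation}
The conditional entropy on the right does not depend on $r$, and tends to $0$ as $t\to\infty$. By \eqref{e.growth} and \eqref{e.noise},
\[\log\Delta_r\le C+C\log\|b_r\|+\sum_i\big(\ell(\eta_{r-1,i})+\ell(\eta'_{r-1,i})\big).\]
Each term has a fixed integrable law; \emph{this is where the first moment is essential}. So $\Delta_r$ is tight and, by \eqref{e.nodes}, the integrands in \eqref{e.KL} are uniformly integrable in $r$ and $t$.

Take any sequences $r_j,t_j\to\infty$ and apply Proposition \ref{p.drift}. The sequences $T^{r_j}b$ and $T^{r_j}b'$ share $t_j$ letters, so $\xi_\infty=\xi'_\infty$ by $(*)$. The nodes stay uniformly transversal to $\xi_{r_j}$ and $\xi'_{r_j}$. By Lemma \ref{l.J}, outside $\Omega_0$ the values of $\tau D_{r_j}$ at the nodes converge to $\tau(s)$, and $\ell(\tau(s))\le\eps$. On $\Omega_0$ they equal $1$. Uniform integrability now gives the stated bound.

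Finally, $z$ and the class are functions of finite-valued variables and of a variable independent of $b$. So they carry finite information about $b$. The argument for \eqref{e.KL} bounds the further information in $O_0$, because $D_0$ is bounded at the nodes.
\end{proof}

\begin{proposition}\label{p.pair}
For $\eps$ small enough, there is a sequence of pairs as in Proposition \ref{p.drift} for which, with positive probability, the class is not $\Omega_0$ and $\bar v$ is generic.
\end{proposition}

\begin{proof}
Almost every pair of flags for $\nu_F\otimes\nu_F$ is opposite, and $\xi$ can be approximated by functions of finitely many letters. So there are a compact set $\cl K$ of opposite pairs, an integer $l$ and $\eps_0>0$ with the following property. Suppose that $b,b'$ have law $\beta$, and that the joint law of their first $l$ letters is within $\eps_0$ of $\mu^{\otimes l}\otimes\mu^{\otimes l}$ in total variation. Then $(\xi(b),\xi(b'))\in\cl K$ with probability at least $3/4$.

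Choose $\eps$, and then $t$, so that $2l\limsup_rI_{r,t}<\eps_0^2$. Put
\[i_r=I(b;\cl O_r\mid b_{\le r+t}),\qquad e_r=I(b_{r+t+1};\cl O_r\mid b_{\le r+t}).\]
The chain rule gives $i_r=i_{r-1}-e_{r-1}+I_{r,t}$. Since $i_r\ge0$ and $i_0<\infty$,
\[\limsup_{n\to\infty}\frac1n\sum_{r<n}e_r\le\limsup_{r\to\infty}I_{r,t}.\]
The letters are independent and $\cl O_r$ increases with $r$. So a second use of the chain rule gives
\[I\big(b_{r+t+1},\ldots,b_{r+t+l}\,;\ \cl O_r,b_{\le r+t}\big)\le e_r+\cdots+e_{r+l-1}.\]
The right side is less than $\eps_0^2/2$ for infinitely many $r$.

For these $r$, let $q'$ be a copy given $(\cl O_r,b_{\le r+t})$. By Pinsker's inequality, the two blocks of $l$ letters following position $r+t$ have joint law within $\eps_0$ of the product law. So with probability at least $1/2$, the class is not $\Omega_0$ and $(\xi_{r+t},\xi'_{r+t})\in\cl K$. These are $(r+t)$-pairs. Since $t$ is fixed, $\Delta_{r+t}$ is tight by \eqref{e.growth} and \eqref{e.noise}. As $\cl K$ is compact, Proposition \ref{p.drift}(1) completes the proof.
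\end{proof}

\subsection{Extending the morphism}

\begin{proof}[Proof of Proposition \ref{p.dich}]
Fix an outcome given by Proposition \ref{p.pair}. We omit $\tau$ from the notation. Since $s$ centralizes $\rho(N)$, we may replace $s_j$ by $s_js^{-1}$ in \eqref{e.D}. Then $D$ is the second component of $\varphi$.

By Lemma \ref{l.gen}, $J$ projects onto $Z^\circ$. So the central diagonalizable part of $J$ projects onto $A$, and contains the graph of a morphism $\chi:A\to\cl E^\times$. We have $\chi(a)\rho(n)\chi(a)^{-1}=\rho(ana^{-1})$, and $\chi(A)$ commutes with every $D(x)$.

Decompose $\cl E$ into weight spaces for conjugation by $\chi(A)$. Along a subsequence, the value of each weight at $\log a_j$ is either bounded below or tends to $-\infty$. Let $\cl E^-$ be the sum of the weight spaces of the second kind. It is a nilpotent associative algebra normalized by $J$. Neither $0$ nor a positive root is among its weights.

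\textbf{An exact relation.} We claim that there is $t\in\cl E$ such that
\begin{equation}\label{e.exact}
\rho(\nn(x\bar v))\,t\,\rho(x)^{-1}\in D(x)+\cl E^-\qquad\text{for all $x$ near }e.
\end{equation}
As $\bar v$ is generic, we can write $\bar v_j=n_j\bar vz_jn'_j$, where $n_j,n'_j\in N$ and $z_j\in Z$ tend to $e$. Choose $(z_j,c_j)\in J$ tending to $e$, and put
\[t_j=c_j\,\rho(n'_j)\,\chi(a_j)^{-1}s_j\,\chi(a_j)\,\rho(n_j).\]
Using $\nn(xn_j^{-1}\bar v_j)=z_j^{-1}\nn(x\bar v)z_jn'_j$ in \eqref{e.D}, we find
\[\rho(\nn(x\bar v))\,t_j\,\rho(x)^{-1}=\chi(a_j)^{-1}\big(c_jD_j(xn_j^{-1})\big)\chi(a_j).\]
The expression in parentheses on the right tends to $D(x)$, which has weight zero. So the right side tends to $D(x)$ modulo $\cl E^-$. The left side ranges in a fixed finite-dimensional space of functions of $x$, whose image modulo $\cl E^-$ is closed. This proves the claim. Note that $t$ is invertible, because $D(x)+\cl E^-=D(x)(1+\cl E^-)$.

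\textbf{A group projecting onto $H$.} In $\mathbf H\times\cl E_{\mathbb C}^\times$, consider the connected algebraic subgroups
\[\mathbf U=\{u(x)=(x,\rho(x)):x\in\mathbf N\},\qquad\mathbf Q=\big(\bar{\mathbf N}\times(1+\cl E^-_{\mathbb C})\big)\rtimes\mathbf J.\]
Let $\cl V$ be the Zariski closure of $\mathbf Q\mathbf U$, which is irreducible. Let $\mathbf L$ be the stabilizer of $\cl V$ for right multiplication. It contains $\mathbf U$, and it contains $\mathbf J$, which normalizes $\mathbf U$. Relation \eqref{e.exact} says that
\[u(x)\,(\bar v,t^{-1})\in\mathbf Q\,u(\nn(x\bar v))\]
for a Zariski-dense set of $x$. So $(\bar v,t^{-1})\in\mathbf L$. Therefore the projection of the real Lie algebra $\fk l$ to $\fk h$ contains $\fk p+\Ad(\bar v)\fk p=\fk h$.

Next let $(e,g)\in\mathbf L$. The set $\mathbf Q\mathbf U$ is open in $\cl V$, so $u(x)(e,g)\in\mathbf Q\mathbf U$ for a dense set of $x$. Comparing first coordinates gives $u(x)(e,g)u(x)^{-1}\in\mathbf Q$. This is a closed condition, so it also holds for $x=e$. Hence
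\begin{equation}\label{e.ker}
\fk l\cap\cl E\subset\cl E^-+\fk j_0,\qquad\text{where }\fk j_0=\fk j\cap\cl E.
\end{equation}

\textbf{The Levi factor.} By Mostow's theorem \cite{Mo}, $\mathbf J$ lies in a maximal reductive subgroup of $\mathbf L$ defined over $\R$. The Lie algebra of this subgroup projects onto $\fk h$. So it has an ideal that is the graph of a morphism $\psi:\fk h\to\cl E$, and this graph is normalized by $\fk j$. In particular, $\psi$ sends each root space of $\fk h$, and $\fk z$, into the weight space of $\cl E$ with the same weight.

If $E$ lies in a positive root space, then $d\rho(E)-\psi(E)\in\fk l\cap\cl E$ has that root as its weight. It vanishes by \eqref{e.ker}. If $(E,E')\in\fk j$, then $E'-\psi(E)\in\fk l\cap\cl E$ has weight zero, so it lies in $\fk j_0$. Thus $\psi$ extends $d\rho$, and the graph of $\psi|_{\fk z}$ lies in $\fk j\subset\Lie\cl G$. In particular $\psi(\fk p)\subset\fk s$.

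It remains to see that $\psi$ can be taken with values in $\fk s$. The two components $\psi_1,\psi_2$ of $\psi$ make $V_0$ and $\fk s$ into $\fk h$-modules. The embedding $\fk s\to\End V_0$ is $\fk p$-equivariant. A vector killed by $\fk p$ in a finite-dimensional $\fk h$-module is killed by $\fk h$, so this embedding is $\fk h$-equivariant. Hence $\psi_1(\fk h)$ normalizes the image of $\fk s$. The preimage of that image under $\psi_1$ is then an ideal containing $\fk p$, so it is $\fk h$. The resulting morphism $\fk h\to\fk s$ agrees with $\psi$ on $\fk p$ and satisfies (b).
\end{proof}

\section{Semisimple Zariski closure: measure classification}\label{s.class}

Throughout this section $\mu$ has finite first moment. We work in a slightly wider setting, in which $N$ acts on $X=G/R$ through any morphism $\rho:N\to G$ with $\Ad$-unipotent image.

\subsection{Untwisting}

\begin{lemma}\label{l.untwist}
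Let $\Phi$ be a family carried by $X_{\fk r}$. Let $\psi:H\to N_G(\fk r)$ be a morphism such that $\Phi(b,hp)=\psi(p)^{-1}\Phi(b,h)$ for $p\in P^\circ$. Then $\psi(h)\Phi(b,h)$ takes its values in a finite $\psi(\Gamma)$-orbit $F$.

Suppose moreover that $\Phi$ is ergodic, and that $\psi(n)$ and $\rho(n)$ act identically on $X_{\fk r}$ for all $n\in N$. Then each element of $F$ is a finite convex combination of homogeneous measures.
\end{lemma}

\begin{proof}
Let $\Gamma$ act through $\psi$. The measure $m_{b,j}=\psi(h)\Phi(b,h)$ depends only on $b$ and $j=hP^\circ$. For each $b$, the index $j$ takes $[P_\mu:P^\circ]$ values, and $m_{gb,gj}=gm_{b,j}$. So the averages $\bar m_b$ over $j$ are the limit measures of a stationary measure $\bar m$ on $X_{\fk r}$. By Theorem \ref{t.el}, $\bar m$ is $\Gamma$-invariant. Hence $\bar m_b=\bar m$, and each $m_{b,j}$ has bounded density with respect to $\bar m$.

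Let $F_b\subset L^2(\bar m)$ be the finite set of these densities. The group $\Gamma$ acts isometrically on finite subsets of $L^2(\bar m)$, for the Hausdorff distance. So for independent $w_r,b,b'$ we have
\[d(F_b,F_{b'})=d(F_{w_rb},F_{w_rb'}),\]
and the right side tends to $0$ in probability by $(*)$. Thus $F_b$ is a constant $\Gamma$-invariant set $F$. It is a single orbit because $\cl B$ is ergodic.

Under the further hypotheses, each $\Gamma$-invariant set $X'$ defines an invariant function $1_{X'}(\psi(h)y)$ on $\Omega$. So $\bar m$ is $\Gamma$-ergodic. It therefore has finitely many ergodic components for the finite-index subgroup $\Gamma'$ acting trivially on $F$. Each element of $F$ is a convex combination of these components. They are homogeneous by Theorem \ref{t.el}, applied to a measure with finite first moment whose support generates a dense subgroup of $\Gamma'$.
\end{proof}

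\subsection{Homogeneous components}

\begin{proof}[Proof of Theorem \ref{t.fam}]
We argue by induction on $\dim X$, in the wider setting above. Apply Lemma \ref{l.proj} to the map sending a point to the Lie algebra of its stabilizer, viewed in the projective space of $\bigwedge\fk g$. It shows that $\Phi$ is carried by one set $X_{\fk r}$, with $\fk r$ normalized by $\rho(N)$. By ergodicity, $\Phi$ is carried by one orbit of $N_G(\fk r)^\circ$. Replacing $G$ by this group and $X$ by this orbit, we may assume that $G$ is connected and $R^\circ$ is normal. Then $X=S/\Lambda$ with $S=G/R^\circ$, and Proposition \ref{p.dich} applies.

\textbf{Case (b).} By the Levi--Malcev theorem, the morphism $\fk h\to\fk s$ lifts to $\fk g$. Since $G$ is linear and $\mathbf H$ is simply connected, the lift integrates to a morphism $\psi:H\to G$. It agrees with $\rho$ on $N$ modulo $R^\circ$. Lemma \ref{l.untwist} gives the conclusion. This case includes $\dim X=0$.

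\textbf{Case (a).} Let $W<S$ be the one-parameter subgroup. For almost every $(b,h)$ and $\Phi(b,h)$-almost every $y$, the $W$-orbit of $y$ equidistributes to an ergodic measure $m_y$ with $y$ in its support. By Theorem \ref{t.ratner}, $m_y$ is the invariant measure on a closed orbit $L_yy$, where $L_y\supset W$ is the identity component of the stabilizer of $m_y$. Since $\rho(N)$ centralizes $W$, the map $y\mapsto\Lie L_y$ is $N$-equivariant. By Lemma \ref{l.proj}, $L_y$ is almost surely a fixed group $L$ normalized by $\rho(N)$. In particular each $\Phi(b,h)$ is $L$-invariant.

By the countability in Theorem \ref{t.ratner}, the points with $L_y=L$ lie in countably many $N_S(L)$-orbits. By ergodicity, $\Phi$ is carried by one of them, $N_S(L)y_0$. Let $G'$ be the preimage of $N_S(L)$ in $G$, and let $R'$ be the stabilizer in $G'$ of the closed set $Ly_0$. The space $X'=G'/R'$ parametrizes the $L$-orbits in $G'y_0$, and $\dim X'<\dim X$.

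Integrating the invariant probability measures of these orbits gives a $G'$-equivariant map $\Prob(X')\to\Prob(X)$. It sends homogeneous measures to homogeneous measures. The projection of $\Phi$ to $X'$ is an ergodic family, and this map sends it back to $\Phi$. So the conclusion for $\Phi$ follows from the induction hypothesis.
\end{proof}

\subsection{Stationary measures}

\begin{proof}[Proof of Theorem \ref{t.main}]
Let $\Psi(b,h)=h^{-1}\nu_b$, and let $\Psi=\int\Phi\,d\kappa(\Phi)$ be its ergodic decomposition. The group $P_\mu\times G$ acts continuously, for convergence in measure, on maps with values in $\Prob(X)$ by
\[((p,g)\Phi)(b,h)=g\Phi(b,hp).\]
The diagonal copy of $A$ permutes the ergodic families and fixes $\Psi$. So it preserves $\kappa$.

\textbf{Choosing one morphism.} Attach two subalgebras to an ergodic family $\Phi$: the algebra $\fk r(\Phi)$ of Theorem \ref{t.fam}, and the Lie algebra $\fk q(\Phi)\subset\fk p\oplus\fk g$ of its stabilizer. These are Borel $A$-equivariant maps to Grassmannians. There $A$ acts through diagonalizable matrices with positive eigenvalues, so every recurrent point is fixed. By Poincar\'e recurrence, both maps are $A$-invariant $\kappa$-almost everywhere.

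Disintegrate $\kappa$ over the pair $(\fk r,\fk q)$. Almost every conditional measure $\kappa'$ is $A$-invariant. So the family $\Psi'=\int\Phi\,d\kappa'$ is carried by $X_{\fk r}$ and satisfies
\begin{equation}\label{e.one}
\Psi'(b,hp)=p^{-1}\Psi'(b,h)\qquad(p\in AN).
\end{equation}
Apply Theorem \ref{t.fam} to one ergodic family with the given $(\fk r,\fk q)$. It yields a morphism $\psi:H\to N_G(\fk r)$ such that $\fk q$ contains the graph of $d\psi|_{\fk p}$. This graph then preserves every family with the same $\fk q$. Therefore
\begin{equation}\label{e.two}
\Psi'(b,hp)=\psi(p)^{-1}\Psi'(b,h)\qquad(p\in P^\circ).
\end{equation}

\textbf{Recovering $\nu$.} Let $\mathbb Q$ be the law of $(b,hAN)$, where $b$ has law $\beta$ and $hAN$ is uniform in the compact fibre over $\xi_\mu(b)$. This measure is stationary. By \eqref{e.one}, the measure $\nu'=\int h\Psi'(b,h)\,d\mathbb Q$ is well defined and stationary. The average of the measures $\nu'$ is $\nu$. Since $\nu$ is ergodic, we may fix $(\fk r,\fk q)$ with $\nu'=\nu$.

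By \eqref{e.two} and Lemma \ref{l.untwist}, $\psi(h)\Psi'(b,h)$ takes its values in a finite orbit $F=\psi(\Gamma)m$. Let $\lambda$ be the image of $\mathbb Q$ under
\[(b,hAN)\longmapsto\big(hAN,\ \psi(h)\Psi'(b,h)\big).\]
Then $\lambda$ is stationary and right $M^\circ$-invariant, it has the required projection, and \eqref{e.model} holds.

Finally, let $L$ be the identity component of the stabilizer of $m$. It is normalized by the image of a finite-index subgroup of $\Gamma$, hence by $\psi(H)$. So it is also the identity component of the stabilizer of each $\Psi'(b,h)$. By \eqref{e.one} and \eqref{e.two}, the connected set $\{\psi(p)^{-1}p:p\in AN\}$ fixes these measures, so it lies in $L$. Thus $(\psi,m)$ is a twisting pair.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.par}]
Let $\nu$ be ergodic and apply Theorem \ref{t.main}. If $\Gamma=H$, the finite orbit $F$ is a point because $H$ is connected. Under the other hypothesis, $d\psi(\fk h)\subset\fk r$, so $\psi(H)$ acts trivially on $X_{\fk r}$. In both cases $m$ is $\psi(H)$-invariant, and hence $AN$-invariant. So $\nu$ is the image under \eqref{e.corr} of the average of $m$ over $M\cap P_\mu$, which is $P_\mu$-invariant.

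Conversely, the image of a $P_\mu$-invariant measure $m$ under \eqref{e.corr} is stationary, with limit measures $\xi_\mu(b)m$. So the map is injective and has a measurable inverse on its image. Ergodic decomposition then gives surjectivity.
\end{proof}

\end{document}
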